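\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\renewcommand{\L}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\loc}[1]{[\![#1]\!]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\title[How many eigenvectors of a graph Laplacian converge?]{How many eigenvectors of a graph Laplacian converge?\\ Sharp thresholds for $k$-NN graphs and $\eps$-graphs}
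\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far into the spectrum the eigenvectors of a $k$-NN graph Laplacian, built from $n$ random points on an $m$-dimensional manifold, approximate the continuum eigenfunctions. For every closed manifold, every smooth positive density and $k\gg\log n$, we prove that a typical eigenvector of index $\sqrt n\ll l\ll n/k$ is spread over at least $cl^2/n$ eigenfunctions. Thus, if multiplicities are bounded, convergence of eigenvectors fails beyond the index $\sqrt n$. We also prove an error estimate, uniform in $l$, which shows that these exponents are sharp. The threshold $\sqrt n$ is attained on almost every flat torus of every dimension $m\ge2$, and the spread $l^2/n$ is attained on every manifold once $l\ge n^{m/(m+1)}$. For fixed $l$ the same estimate gives a rate that is linear in the edge length, up to a factor $n^{o(1)}$, down to the connectivity scale, where the exact rate is $n^{-1/m+o(1)}$. The results also hold for $\eps$-graphs with uniform density.
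\end{abstract}

\maketitle

\section{Introduction}

Spectral clustering, diffusion maps and regression with Laplacian eigenmaps all represent a data set $X=\{x_1,\dots,x_n\}$ by the leading eigenvectors of a graph Laplacian \cite{BN,CL,vL}. When the data are sampled from an $m$-dimensional manifold, the justification is that these eigenvectors approximate the eigenfunctions of a weighted Laplace--Beltrami operator. Two questions arise: how good is the approximation, and for how many eigenvectors does it hold? The second matters whenever the number of eigenvectors in use grows with $n$.

Most of the literature addresses the first question. Following \cite{BIK,GGHS}, Calder and Garc\'ia Trillos \cite{CGT} proved that an eigenvector of fixed index has error $O(\eps)$, where $\eps$ is the edge length, provided that $\eps\gtrsim(\log n/n)^{1/(m+4)}$. Their result covers $\eps$-graphs and $k$-NN graphs. They asked whether the linear rate persists down to the connectivity scale, suggested $n^{-1/m}$ as the optimal rate for eigenvectors, and raised the problem of lower bounds. For $\eps$-graphs, Garc\'ia Trillos, Li and Venkatraman \cite{GLV} have since obtained the rate $n^{-2/(m+4)}$ up to logarithms, which is essentially minimax in $H^1$. Divol \cite{Divol} extended the underlying variance bound to metric measure spaces. Gaussian kernels are treated in \cite{CW,Wahl}, fluctuations in \cite{LGLS,BP}, minimax rates on a known manifold in \cite{CD}, and pointwise rates for $k$-NN kernels in \cite{CTW}. For Poisson clouds of constant intensity in a Euclidean domain, Armstrong and Venkatraman \cite{AV} used stochastic homogenization to reach the percolation threshold, with a relative error $\eps\sqrt{\lambda_l}$ that is explicit in the index $l$.

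Much less is known about the second question. The usual eigenvector bound is a relative error divided by a relative spectral gap, and the typical relative gap at index $l$ is $1/l$. Used in this way, the rates of \cite{AV} and \cite{GLV} reach at most the indices $n^{1/(m+1)}$ and $n^{2/(m+4)}$. Both exponents tend to zero with increasing dimension. We know of no earlier result that locates the index at which convergence fails.

Our contributions are as follows. They concern $k$-NN graphs with an arbitrary smooth positive density, and $\eps$-graphs with uniform density, of degree $k\gg\log n$. We consider the indices $l\ll n/k$, for which the wavelength is longer than an edge. Upper bounds hold up to factors $n^{o(1)}$.

\begin{enumerate}
\item On every manifold, a typical eigenvector of index $l\gg\sqrt n$ has a fixed fraction of its mass outside the span of the $cl^2/n$ nearest eigenfunctions (Theorem \ref{thm:lower}). No choice of $k$ and no deterministic rotation of the eigenfunctions removes this error. If multiplicities are bounded, eigenvectors stop converging at the index $\sqrt n$ at the latest.

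\item We prove error estimates for eigenvalues and eigenvectors that are uniform in $l$ (Theorems \ref{thm:values} and \ref{thm:vectors}). They match the lower bound. The spread is $l^2/n$ on every manifold when $l\ge n^{m/(m+1)}$. The threshold for convergence to eigenspaces is $n^{1/2}$ on almost every flat torus, whatever the dimension, and $n^{m/(m+1)}$ on the round sphere (Corollary \ref{cor:sharp}).

\item For fixed $l$, the linear rate for eigenvectors holds for all $k\gg\log n$, and the exact rate for $k=n^{o(1)}$ is $n^{-1/m+o(1)}$ (Corollary \ref{cor:fixed}). For the eigenvectors of $k$-NN graphs this answers the question of \cite{CGT} and attains the rate suggested there.
\end{enumerate}

The size $l^2/n$ has a simple explanation. A region one wavelength across contains about $n/l$ points, so its effective properties fluctuate by a relative amount $\sqrt{l/n}$. These fluctuations are centered, and they broaden an eigenfunction only at second order, over a relative spectral width $l/n$. Such a window holds $l^2/n$ eigenvalues. This is Rayleigh's scattering law, which has been debated and derived diagrammatically in the physics literature on Euclidean random matrices \cite{GS}. The main obstacle to a proof is that $l/n$ can be far smaller than the error in the eigenvalues. We must therefore separate, without a perturbation expansion, the part of the error that only moves eigenvalues from the part that rotates eigenvectors.

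\subsection{Outline}
Section \ref{sec:setup} contains the set-up, the main results and a description of the proofs. Section \ref{sec:reg} proves weak consistency and a regularity estimate for graph Laplacians. Section \ref{sec:eff} constructs an effective operator on the manifold and estimates its fluctuations and its mean. The main results are proved in Section \ref{sec:proofs}, and a lemma on flat tori in the Appendix.

\section{Set-up and main results}\label{sec:setup}

Let $\M$ be a smooth, closed, connected submanifold of a Euclidean space, of dimension $m\ge2$. Let $\mu$ be a probability measure on $\M$ with a smooth positive density $\rho$. Let $X=\{x_1,\dots,x_n\}$ be i.i.d.\ samples from $\mu$, with empirical measure $\mu_n$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$, and $\ip\cdot\cdot_n$ and $\|\cdot\|_n$ for those of $L^2(\mu_n)$.

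We multiply the induced metric by $\rho^{2/m}$, so that $\mu$ becomes the Riemannian volume. The distance $d$, the balls $B(x,s)$, the gradient $\nabla$ and the Laplace--Beltrami operator $\Delta\ge0$ refer to this new metric. In terms of the induced metric, $\Delta f=-\rho^{-1}\operatorname{div}(\rho^{1-2/m}\operatorname{grad}f)$, which is twice the operator $\Delta_\rho^{NN}$ of \cite{CGT}. Its eigenvalues are $0=\lambda_1<\lambda_2\le\cdots$, with orthonormal eigenfunctions $f_j$. The Euclidean distance satisfies
\begin{equation}\label{eq:dist}
\rho(x)^{1/m}|x-y|=d(x,y)\big(1+O(d(x,y))\big).
\end{equation}
We also allow the \emph{flat case}, in which $\M$ is a flat torus of volume one, $\rho\equiv1$, and $|x-y|$ stands for $d(x,y)$.

\subsection{Graph constructions}
Let $\alpha_m$ be the volume of the unit ball of $\R^m$, and define $\eps$ by
\[k=\alpha_mn\eps^m.\]
In the \emph{symmetric} (respectively \emph{mutual}) $k$-NN graph, $x\sim y$ if one (respectively each) of the two points is among the $k$ Euclidean nearest neighbors of the other. When $\rho$ is constant we also consider the \emph{$\eps$-graph}, in which $x\sim y$ if $\rho^{1/m}|x-y|\le\eps$. In all three cases we set
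\[
\L u(x)=\frac{2(m+2)}{k\eps^2}\sum_{y\sim x}(u(x)-u(y)),\qquad b(u,v)=\ip u{\L v}_n,\qquad b(u)=b(u,u).
\]
The eigenvalues of $\L$ are $0=\lambda_1^n\le\dots\le\lambda_n^n$, and $u_1,\dots,u_n$ are eigenvectors, orthonormal in $L^2(\mu_n)$ and chosen as functions of the adjacency matrix. For a space $V$ of continuous functions, let $\dist(u,V)=\inf_{f\in V}\|u-f\|_n$.

\begin{assumption}\label{ass}
We have $k/\log n\to\infty$ and $k\le n^{1-\kappa_0}$, where $\kappa_0>0$ is fixed and arbitrarily small. We put $l_*=n^{1-\kappa_0}/k$.
\end{assumption}

This assumption is in force throughout, and $n$ is always large. The constants $c,C$, and those implicit in $\asymp$, may depend on $\M$ and $\rho$, but not on $n$, $k$ or $l$. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every $p$. We write $A\prec B$ if, for each $\kappa>0$, outside an event of negligible probability, $A\le n^\kappa B$ holds simultaneously for all values of the parameters in the statement.

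\subsection{Convergence of eigenvalues}
The first result isolates a distortion of the spectral axis that does not depend on the data distribution.

\begin{theorem}[Eigenvalues]\label{thm:values}
There is a deterministic function $\Lambda$, depending only on $m,n,k$ and the type of graph, such that for $2\le l\le l_*$
\[
\frac{|\Lambda(\lambda_l^n)-\lambda_l|}{\lambda_l}\prec\eps+\frac ln+\Big(\frac{l^{1-1/m}}n\Big)^{1/2}.
\]
\end{theorem}

\subsection{Convergence of eigenvectors}
Let $V_l$ be the eigenspace of $\lambda_l$. For $0<\delta\le1$ define
\[
V_l(\delta)=\Span\{f_j:|\lambda_j-\lambda_l|\le\delta\lambda_l\},\qquad
\Gamma_l(\delta)=\sup_{\delta\le t\le1}\ \sup_{x\in\M}\ \frac1{nt}\sum_{|\lambda_j-\lambda_l|\le t\lambda_l}f_j(x)^2 .
\]
By the local Weyl law (Section \ref{sec:geom}), on every manifold
\begin{equation}\label{eq:Gamma}
\frac ln\le\Gamma_l(\delta)\le C\,\frac ln\Big(1+\frac{l^{-1/m}}\delta\Big).
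\end{equation}

\begin{theorem}[Eigenvectors]\label{thm:vectors}
Let $\beta=0$ in the flat case and $\beta=\eps$ otherwise. For $2\le l\le l_*$ and $0<\delta\le1$,
\[
\dist(u_l,V_l(\delta))\prec\Big(\frac{\Gamma_l(\delta)}\delta\Big)^{1/2}+\frac\beta\delta+\eps\,l^{1/m}.
\]
\end{theorem}

The last term is at most $Cn^{-\kappa_0/m}$. It is important that this term is not divided by $\delta$.

\begin{corollary}[Fixed index]\label{cor:fixed}
For fixed $l\ge2$ we have $\dist(u_l,V_l)\prec\eps$ and $\E\dist(u_l,V_l)^2\ge c_l\eps^2k^{-6}$. In particular, if $k=n^{o(1)}$, the root mean square error is $n^{-1/m+o(1)}$.
\end{corollary}

\subsection{Lower bounds and sharp thresholds}

\begin{theorem}[Mixing beyond $\sqrt n$]\label{thm:lower}
There are $c_0,C_0>0$, depending only on $\M$ and $\rho$, with the following property. Let $L,D$ be integers with
\[C_0\sqrt n\le L\le c_0\frac nk,\qquad 0\le D\le c_0\frac{L^2}n,\]
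and let $g_1,\dots,g_{3L}$ be any deterministic orthonormal basis of $\Span\{f_1,\dots,f_{3L}\}$. Then
\[
\frac1L\sum_{l=L}^{2L-1}\E\dist\big(u_l,\Span\{g_j:|j-l|\le D\}\big)^2\ge c_0 .
\]
\end{theorem}

We say that \emph{convergence fails at $L$} if the average of $\E\dist(u_l,V_l)^2$ over $L\le l<2L$ is at least $c_0$.

\begin{corollary}[Sharp thresholds]\label{cor:sharp}\
\begin{enumerate}
\item If the eigenvalues of $\Delta$ have bounded multiplicity, convergence fails at every $L$ with $C\sqrt n\le L\le c_0n/k$.
\item Almost every flat torus has multiplicities at most two, and has a deterministic set of indices of density one such that, for all $l\le l_*$ in this set,
\[\dist(u_l,V_l)\prec\frac l{\sqrt n}+\eps\,l^{1/m}.\]
\item On every manifold, for fixed $\kappa\in(0,\kappa_0)$ and all $n^{m/(m+1)}\le l\le l_*$,
\[\dist\Big(u_l,\Span\Big\{f_j:|j-l|\le n^\kappa\frac{l^2}n\Big\}\Big)\prec n^{-\kappa/2}+\eps\,l^{1/m}.\]
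\item On every manifold, convergence fails at every $L$ with $Cn^{m/(m+1)}\le L\le c_0n/k$. On the round sphere with constant density, for $2\le l\le l_*$,
\[\dist(u_l,V_l)\prec\Big(\frac{l^{1+1/m}}n\Big)^{1/2}+\eps\,l^{1/m}.\]
\end{enumerate}
\end{corollary}

Thus on almost every flat torus the transition occurs at $l=n^{1/2+o(1)}$, for every $m\ge2$ and every degree with $\log n\ll k\le n^{1/2-\kappa_0}$.

\subsection{Outline of proofs and discussion}
For the upper bounds we choose a length $r$ between $\eps$ and the wavelength, and minimize out all degrees of freedom below $r$. This gives an operator $S$ on $L^2(\mu)$ that encodes the eigenvalue problem exactly. The construction is a block-spin transformation \cite{Balaban}, and is related to the localized decompositions of \cite{MP}. Moving one sample point changes $S$ locally and by an amount of order $1/n$, even on a sparse graph. Such sensitivity estimates are familiar from stochastic homogenization \cite{GO}. Ours rests on the compactness method of Avellaneda and Lin \cite{AL}.

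We never compute the mean of $S$. A coupling with a flat point cloud shows that it is close to \emph{some} function of $\Delta$, and a function of $\Delta$ does not rotate eigenfunctions. The centered part is controlled on spectral windows by a matrix concentration inequality. Here we follow an idea of Black, Drogin and Hern\'andez \cite{BDH}, who used the noncommutative Khintchine inequality to prove frequency concentration for the weakly disordered Anderson model; see also \cite{SSW}.

The lower bound is an argument of Cram\'er--Rao type. If a group of eigenvectors stayed close to a deterministic space, the resolvent compressed to that space would respond in a predictable way to the position of each sample point. The sum of these responses would force a variance larger than the size of the resolvent allows.

We note the limits of the results. The upper bounds lose factors $n^{o(1)}$. The lower bound concerns a fixed fraction of the mass, on average over $l$. On a general manifold we do not determine whether the index $\sqrt n$ is reached, because our estimate involves $\beta$ and the behavior of $\Gamma_l(\delta)$ for $\delta\ll l^{-1/m}$. Finally, $k$-NN graphs adapt to the metric in which the sample is uniform, whereas $\eps$-graphs do not. This is why the latter are considered only for constant $\rho$.

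\section{Consistency and regularity of graph Laplacians}\label{sec:reg}

\subsection{Differential geometry}\label{sec:geom}
We use three standard facts; see \cite{Hor,Sogge1,Sogge2}.

\smallskip
\noindent(G1) \emph{Weyl laws.} We have $\#\{j:\lambda_j\le t\}=c_mt^{m/2}+O(t^{(m-1)/2})$ for $t\ge1$, and
\[\sup_x\sum_{\omega\le\sqrt{\lambda_j}\le\omega+1}f_j(x)^2\le C(1+\omega)^{m-1},\qquad\omega\ge0.\]

\noindent(G2) \emph{Bernstein inequality.} Let $s\le C$ and $\varphi\in\Span\{f_j:\lambda_j\le Cs^{-2}\}$, and put
\[\Phi_\varphi(x)^2=s^{-m}\int(1+d(x,y)/s)^{-2m-2}\varphi(y)^2\,d\mu(y).\]
Then $|\nabla^i\varphi|\le C's^{-i}\Phi_\varphi(x)$ on $B(x,4s)$ for $0\le i\le3$. This follows from the rapid decay at scale $s$ of the kernel of a smooth spectral cutoff and of its derivatives.

\smallskip
\noindent(G3) \emph{Radial kernels.} Let $K$ be a smooth radial function on $\R^m$, supported in a small ball of radius $R$ about the origin, and write its Fourier transform as $F(|\xi|^2)$. The kernel of $F(\Delta)$ vanishes for $d(x,y)>R$, and differs from $K(d(x,y))$ by at most
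\[CR^2\max_{i\le i_0}R^i\|\nabla^iK\|_\infty,\qquad i_0=i_0(m).\]
This follows from finite propagation speed and the Hadamard parametrix, whose leading coefficient is $1+O(d(x,y)^2)$. In the flat case the difference is zero.

\subsection{Concentration of measure}
Let $\tau=(\log n/k)^{1/(m+3)}$, so that $\tau\to0$. Fix a partition of $\M$ into cells $U$ of diameter at most $\tau\eps$ and measure at least $c(\tau\eps)^m$. Define the event
\[\G=\{|\mu_n(U)-\mu(U)|\le\tau\mu(U)\text{ for all cells }U\}.\]
Chernoff's bound gives $\mathbb P(\G^c)\le Cn\exp(-c\tau^{m+2}k)$, which is negligible. On $\G$, every ball $B$ of radius at least $\eps/10$ has $\mu_n(B)=(1+o(1))\mu(B)$. Together with \eqref{eq:dist}, this gives
\begin{equation}\label{eq:edges}
d(x,y)\le(1-o(1))\eps\quad\Longrightarrow\quad x\sim y\quad\Longrightarrow\quad d(x,y)\le(1+o(1))\eps
\end{equation}
for distinct $x,y\in X$. Estimates stated ``on $\G$'' are deterministic, including those written with $\prec$.

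Inserting or deleting a point changes at most one entry of any other point's list of nearest neighbors. Hence, if two clouds in $\G$ differ by moving a point from $x$ to $x'$, then
\begin{equation}\label{eq:move}
\text{their graphs differ in at most $Ck$ edges, each lying in $B(x,3\eps)$ or in $B(x',3\eps)$.}
\end{equation}

We also need the matrix Efron--Stein inequality. Here $\|\cdot\|_p$ is the Schatten norm.

\begin{lemma}[{\cite[Theorem 4.2]{PMT}}]\label{lem:ES}
Let $Z$ be a bounded, centered, Hermitian matrix function of independent variables $x_1,\dots,x_n$. Let $Z^{(i)}$ be obtained by resampling $x_i$, and let $V=\frac12\sum_i\E[(Z-Z^{(i)})^2\mid x_1,\dots,x_n]$. Then $\E\|Z\|_{2p}^{2p}\le(4p)^p\,\E\|V\|_p^p$ for every integer $p\ge1$.
\end{lemma}

\subsection{Weak consistency}
For a function on $X$, the symbols $\avg_B$, $\max_B$ and $\osc_B$ refer to the points of $X\cap B$. Fix a smooth $\phi\ge0$ that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. For $x\in\M$ and $y\in X$ define
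\[
Ju(x)=\frac{\sum_i\phi(d(x,x_i)/\eps)u(x_i)}{\sum_i\phi(d(x,x_i)/\eps)},\qquad
|\nabla_\eps u|(y)^2=\eps^{-2}\avg_{B(y,10\eps)}|u-u(y)|^2 .
\]
We call $\Phi$ an \emph{envelope} of a smooth function $\varphi$ at scale $s\in[\eps,C]$ if $|\nabla^i\varphi|\le s^{-i}\Phi(x)$ on $B(x,4\eps)$ for all $x\in\M$ and $0\le i\le3$. A function as in (G2) has the envelope $C\Phi_\varphi$, and $\|\Phi_\varphi\|+\|\Phi_\varphi\|_n\le C\|\varphi\|$ on $\G$.

\begin{lemma}\label{lem:basic}
Let $u\in L^2(\mu_n)$, and let $\varphi$ have envelope $\Phi$ at scale $s$. The following hold on $\G$, with $\gamma=o(1)+C\eps/s$.
\begin{enumerate}
\item $\|Ju\|\le C\|u\|_n$ and $\|\nabla Ju\|+\|\nabla_\eps u\|_n\le Cb(u)^{1/2}$.
\item For every union $A$ of cells,
\[\|(u-\varphi)\one_A\|_n=(1+o(1))\|(Ju-\varphi)\one_A\|+O\big(\eps b(u)^{1/2}+\tau\eps s^{-1}\|\Phi\|_n\big).\]
\item $b(\varphi)\le Cs^{-2}\|\Phi\|_n^2$ and $|\L\varphi|\le\gamma(\eps s)^{-1}\Phi$.
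\item $|b(u,\varphi)-\ip u{\Delta\varphi}_n|\le\gamma\big(s^{-1}b(u)^{1/2}+s^{-2}\|u\|_n\big)\|\Phi\|_n$.
\item $\lambda_l^n\asymp\lambda_l\asymp l^{2/m}$ for $2\le l\le cn/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two points at distance at most $10\eps$ are joined by a chain of boundedly many balls of radius $\eps/8$ in which consecutive balls intersect. Each ball contains $\asymp k$ sample points, and by \eqref{eq:edges} consecutive balls are completely connected. Averaging over paths through the chain gives $\|\nabla_\eps u\|_n^2\le Cb(u)$. The denominator in $J$ is $\asymp k$ and $J1=1$, so
\begin{equation}\label{eq:J}
|Ju(x)-u(y)|+\eps|\nabla Ju(x)|\le C\eps|\nabla_\eps u|(y),\qquad y\in X,\ x\in B(y,\eps).
\end{equation}
With Jensen's inequality, this proves (1). The measure $\sum_U\mu(U)^{-1}\mu_n|_U\otimes\mu|_U$ has marginals $\mu_n$ and $(1+O(\tau))\mu$. The triangle inequality in its $L^2$ space, together with \eqref{eq:J}, proves (2). The first part of (3) is immediate.

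Put $c_\eps=(m+2)/(\alpha_m\eps^{m+2})$ and $h(x,y)=\one_{x\sim y}(\varphi(x)-\varphi(y))$. Then
\[b(u,\varphi)=c_\eps\iint(u(x)-u(y))h(x,y)\,d\mu_nd\mu_n,\qquad\L\varphi(x)=2c_\eps\int h(x,y)\,d\mu_n(y).\]
For $x\in U$ and $y\in U'$ let
\[\tilde h(x,y)=\frac1{\mu_n(U)\mu_n(U')}\iint_{U\times U'}\one_{d(x',y')\le\eps}\,(\varphi(x')-\varphi(y'))\,d\mu(x')d\mu(y').\]
The difference $h-\tilde h$ vanishes for $d(x,y)>2\eps$ and is always $O(\eps s^{-1}\Phi(x))$. It is $o(\eps s^{-1}\Phi(x))$ outside an annulus $|d(x,y)-\eps|\le o(\eps)$, which has $\mu_n$-measure $o(\eps^m)$. So replacing $h$ by $\tilde h$ changes $\L\varphi$ by $o(1)(\eps s)^{-1}\Phi$. By Cauchy--Schwarz, it changes $b(u,\varphi)$ by $o(1)s^{-1}\ip{|\nabla_\eps u|}\Phi_n$. Taylor expansion in normal coordinates gives
\[2c_\eps\int\tilde h(x,y)\,d\mu_n(y)=\Delta\varphi(x)+O\big((\tau+\eps/s)s^{-2}\Phi(x)\big).\]
Since $\tilde h$ is antisymmetric, (3) and (4) follow.

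For (5), apply the min-max principle first to the restrictions of $f_1,\dots,f_l$, using (2) with $u=0$ and (3). Then apply it to $Ju_1,\dots,Ju_l$, using (1) and (2) with $\varphi=0$.
\end{proof}

\subsection{H\"older regularity}

\begin{lemma}\label{lem:holder}
For every $\alpha\in(0,1)$ there is $C=C(\alpha)$ such that on $\G$, for all $x\in\M$, $C\eps\le s\le1/C$ and $u\in L^2(\mu_n)$,
\[\max_{B(x,4\eps)}|u|+\Big(\frac s\eps\Big)^\alpha\osc_{B(x,4\eps)}u\le C\Big(\avg_{B(x,s)}u^2\Big)^{1/2}+Cs^2\max_{B(x,s)}|\L u| .\]
\end{lemma}

\begin{proof}
Let $e(s)$ be the standard deviation of $u$ on $X\cap B(x,s)$. We claim that for a small $\theta=\theta(\alpha,m)$ there is $A$ such that, for $n\ge A$ and $A\eps\le s\le1/A$,
\begin{equation}\label{eq:excess}
e(\theta s)\le\theta^\alpha\Big(e(s)+As^2\max_{B(x,s)}|\L u|\Big).
\end{equation}
Otherwise take counterexamples with $A\to\infty$. Normalize them so that $u$ has mean zero on $B(x,s)$ and the bracket equals one. Let $\zeta$ be a cutoff that equals $1$ on $B(x,s/2)$, is supported in $B(x,3s/4)$, and has Lipschitz constant $C/s$. The identity
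\[(\zeta u(y)-\zeta u(z))^2=(u(y)-u(z))(\zeta^2u(y)-\zeta^2u(z))+u(y)u(z)(\zeta(y)-\zeta(z))^2\]
gives $b(\zeta u)\le\ip{\L u}{\zeta^2u}_n+Cs^{m-2}\le Cs^{m-2}$.

By Lemma \ref{lem:basic}(1), the functions $z\mapsto J(\zeta u)(\exp_x(sz))$ are bounded in $H^1$ of the unit ball. A subsequence converges in $L^2$ to a function $\bar u$, and $\|\bar u\|_{L^2}\le C(m)$ by Lemma \ref{lem:basic}(2). Apply Lemma \ref{lem:basic}(4) to $\zeta u$ and a rescaled test function supported in $B(x,s/3)$. Since $\gamma\to0$ and $s^2\max|\L u|\to0$, and since \eqref{eq:J} allows us to pass from sums to integrals, $\bar u$ is harmonic in the ball of radius $1/3$. Thus $|\bar u-\bar u(0)|\le C\theta$ on the ball of radius $\theta$. Lemma \ref{lem:basic}(2), applied to $\zeta(u-\bar u(0))$, now gives $\limsup e(\theta s)\le C\theta$. This is a contradiction if $C\theta<\theta^\alpha$, which proves the claim.

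We may assume $\theta A\ge10$. Iterating \eqref{eq:excess} gives $e(\theta^js)\le C\theta^{j\alpha}(e(s)+s^2\max|\L u|)$ down to a radius in $[10\eps,A\eps]$. The differences between the means over successive balls obey the same bound, and so are summable. Finally, $u(y)$ equals the average of $u$ over the neighbors of $y$ plus $O(\eps^2|\L u(y)|)$. This turns the mean square bounds on the last ball into the stated pointwise bounds.
\end{proof}

\section{The effective operator}\label{sec:eff}

\subsection{Construction}
A pair $(r,\lambda)$ is \emph{admissible} if $r$ is a power of $2$,
\[r\ge\eps\log n,\qquad(\log n)^{-1}\le\lambda\le(r\log^4n)^{-2},\]
and, except in the flat case, $r\le\sqrt\eps$. Then $\lambda r^2\to0$ and $R:=r\log^2n\to0$. All estimates in this section are uniform over admissible pairs.

Fix a smooth radial probability density on the unit ball of $\R^m$, rescale it to the ball of radius $r$, and write its Fourier transform as $q(|\xi|^2)$. Then $|q|\le1$, $|1-q(t)|\le r\sqrt t$, and $q(t)\ge\cos1>\frac12$ for $t\le r^{-2}$. On $\G$ define
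\[Q=q(\Delta)J:L^2(\mu_n)\to L^2(\mu),\qquad H=\L-\lambda+r^{-2}Q^*Q .\]
We have $Q1=1$. By (G3), $Qu(x)=\ip{\psi_x}u_n$, where $\psi_x$ is supported in $B(x,2r)$ and $|\psi_x|\le Cr^{-m}$. Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:coercive}
\|u\|_n^2\le C\big(\|Qu\|^2+r^2b(u)\big),\qquad\text{and hence}\qquad H\ge cr^{-2}.
\end{equation}
The effective operator on $L^2(\mu)$ is
\[S=r^{-2}(1-T),\qquad T=r^{-2}QH^{-1}Q^*,\]
where we set $T=0$ off $\G$. On $\G$,
\begin{equation}\label{eq:var}
\ip v{Sv}=\min_u\big\{b(u)-\lambda\|u\|_n^2+r^{-2}\|Qu-v\|^2\big\},
\end{equation}
and the minimizer is $u_v=r^{-2}H^{-1}Q^*v$. For $v\equiv1$ it equals $1+\lambda H^{-1}1$.

\begin{lemma}\label{lem:exact}
On $\G$, the operators $S$ and $\L-\lambda$ have the same number of negative eigenvalues, and their kernels have the same dimension. If $\L u=\lambda u$, then $SQu=0$.
\end{lemma}

\begin{proof}
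With $B=r^{-1}QH^{-1/2}$ we have $\L-\lambda=H^{1/2}(1-B^*B)H^{1/2}$ and $r^2S=1-BB^*$. The operators $B^*B$ and $BB^*$ have the same nonzero eigenvalues. If $\L u=\lambda u$, then $Hu=r^{-2}Q^*Qu$, and so $Qu=TQu$.
\end{proof}

\begin{lemma}\label{lem:decay}
There is $a>0$ such that on $\G$ the function $u=r^{-2}H^{-1}\psi$ satisfies, for all $\psi\in L^2(\mu_n)$ and $x\in\M$,
\[\max_{B(x,4\eps)}|u|\le C\psi^*(x),\qquad\osc_{B(x,4\eps)}u\prec\frac\eps r\,\psi^*(x),\qquad\text{where }\ \psi^*(x)=\max_{y\in X}e^{-ad(x,y)/r}|\psi(y)| .\]
In particular, the kernel of $T$ satisfies $|T(x,y)|\le Cr^{-m}e^{-ad(x,y)/r}$.
\end{lemma}

\begin{proof}
We use the Combes--Thomas argument \cite{CT}. Let $\omega=e^{-2ad(x,\cdot)/r}$. The matrix $\L$ has range $2\eps$ and absolute row sums $O(\eps^{-2})$. The matrix $r^{-2}Q^*Q$ has range $4r$ and absolute row sums $O(r^{-2})$. By symmetry of $H$, the difference $\ip{\omega^2u}{Hu}_n-\ip{\omega u}{H\omega u}_n$ involves $\omega$ only through the factors $(\omega(y)-\omega(z))^2$. It is therefore bounded by $Ca^2r^{-2}\|\omega u\|_n^2$. For small $a$, \eqref{eq:coercive} gives
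\[\|\omega u\|_n\le C\|\omega\psi\|_n\le Cr^{m/2}\psi^*(x).\]
We have $r^2\L u=\psi+\lambda r^2u-Q^*Qu$, and $|Q^*Qu(y)|^2\le C\avg_{B(y,4r)}u^2$. So Lemma \ref{lem:holder} with $s=r$ gives, for every $y\in\M$,
\[\omega(y)\Big(\max_{B(y,4\eps)}|u|+(r/\eps)^\alpha\osc_{B(y,4\eps)}u\Big)\le C\psi^*(x)+C\lambda r^2\max_X\omega|u| .\]
Take the supremum over $y$ and absorb the last term. Both estimates follow, since $\alpha<1$ is arbitrary. The choice $\psi=\psi_y$ gives the bound on $T$.
\end{proof}

\subsection{Fluctuations}
Let $N=\lambda+\min(\Delta,r^{-2})$. For $v\in L^2(\mu)$, let $v_x$ be its mean on $B(x,r)$, and set
\[[v]_x^2=r^{-m}\int e^{-ad(x,\cdot)/r}\big(r^{-2}|v-v_x|^2+\lambda v^2\big)\,d\mu .\]
Split $v=v'+v''$ with $v'=\one_{\Delta\le r^{-2}}v$. The Poincar\'e inequality on the balls $B(x,jr)$, $j\ge1$, gives
\[[v]_x^2\le Cr^{-m}\int e^{-ad(x,\cdot)/2r}\big(|\nabla v'|^2+r^{-2}|v''|^2+\lambda v^2\big)\,d\mu .\]
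Consequently, with the first inequality holding on $\G$,
\begin{equation}\label{eq:sum}
\int[v]_x^2\,d(\mu+\mu_n)(x)\le C\ip v{Nv},\qquad[v]_x^2\le Cr^{-m}\ip v{Nv}.
\end{equation}

\begin{lemma}\label{lem:sens}
Suppose that two clouds $X,X'$ in $\G$ differ by moving one point from $x$ to $x'$. Then their effective operators satisfy, for all $v,w\in L^2(\mu)$,
\[|\ip v{(S'-S)w}|\prec\frac1n\big([v]_x[w]_x+[v]_{x'}[w]_{x'}\big).\]
\end{lemma}

\begin{proof}
Let $u=u_v$ be the minimizer for $v$ on $X$, and let $u'$ be the minimizer for $w$ on $X'$. For $y\in\M$ we have
\[u-v_y=r^{-2}H^{-1}\psi,\qquad\psi=Q^*(v-v_y)+\lambda r^2v_y,\qquad\psi^*(y)\le Cr[v]_y .\]
Lemma \ref{lem:decay} therefore gives
\begin{equation}\label{eq:uv}
\max_{B(y,4r)}|u-v_y|\le Cr[v]_y,\qquad\sqrt\lambda\max_{B(y,4r)}|u|\le C[v]_y,\qquad\osc_{B(y,4\eps)}u\prec\eps[v]_y,
\end{equation}
and likewise for $u'$ and $w$. Extend $u$ and $u'$ to $X\cup X'$ by their values at a nearest point. The Euler--Lagrange equation of \eqref{eq:var} shows that
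\[\ip v{Sw}=b(u,\varphi)-\lambda\ip u\varphi_n+r^{-2}\ip{Qu-v}{Q\varphi-w}\]
for every function $\varphi$ on $X$. Use this with $\varphi=u'$, and use the corresponding identity on $X'$ with the test function $u$. Subtracting, we obtain
\begin{align*}
\ip v{(S'-S)w}={}&(b'-b)(u,u')-\frac\lambda n\big(uu'(x')-uu'(x)\big)\\
&+r^{-2}\ip{(Q'-Q)u}{Q'u'-w}+r^{-2}\ip{Qu-v}{(Q'-Q)u'} .
\end{align*}
Each edge has weight $C/(nk\eps^2)$ in $b$, so \eqref{eq:move} and \eqref{eq:uv} bound the first line. The function $(J'-J)u$ is supported in the balls $B(y,\eps)$, $y\in\{x,x'\}$, where it is $\prec\eps[v]_y/k$. Hence $(Q'-Q)u$ is a sum of two functions, supported in the balls $B(y,2r)$ and of size $\prec r^{-m}\eps[v]_y/n$. By \eqref{eq:uv}, $\int_{B(y,2r)}|Q'u'-w|\,d\mu\le Cr^{m+1}[w]_y$. Since $\eps\le r$, this bounds the third term. The fourth is treated in the same way.
\end{proof}

For a set $I$ of indices, let $\Pi_I$ be the orthogonal projection onto $\Span\{f_j:j\in I\}$, and put
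\[\nu_I=\sup\{[v]_x^2:\ x\in\M,\ v=\Pi_Iv,\ \ip v{Nv}\le1\}.\]
We have
\begin{equation}\label{eq:nu}
\nu_I\le Cr^{-m}\ \text{ always},\qquad\nu_I\le C\sup_x\sum_{j\in I}f_j(x)^2\ \text{ if }\lambda+\lambda_j\asymp t\le r^{-2}\text{ for all }j\in I.
\end{equation}
The first bound is \eqref{eq:sum}. For the second, (G2) gives $[v]_x^2\le C(\|\nabla v\|_\infty^2+\lambda\|v\|_\infty^2)\le Ct\|v\|_\infty^2$, and we apply Cauchy--Schwarz.

\begin{proposition}\label{prop:fluct}
Simultaneously for all admissible $(r,\lambda)$ and all intervals $I,I'$ of indices,
\[\big\|\Pi_IN^{-1/2}(S-\E S)N^{-1/2}\Pi_{I'}\big\|\prec\Big(\frac{\nu_I+\nu_{I'}}n\Big)^{1/2}.\]
\end{proposition}

\begin{proof}
Negligible errors can be ignored, because $\nu_I\ge c\lambda r^2$ for nonempty $I$. The operator $T$ is the product of $q(\Delta)$, an operator of norm $O(1)$, and $q(\Delta)$. Since $q(t)$ decays faster than any power of $r^2t$, we may discard the indices with $\lambda_j>n^2$. The operator in the statement is then a matrix $Z$ of size at most $n^C$.

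Resample $x_i$ to $x_i'$. If both clouds are in $\G$, Lemma \ref{lem:sens} gives, with $\tilde w=N^{-1/2}\Pi_{I'}w$,
\[\|(Z-Z^{(i)})w\|^2\prec n^{-2}\nu_I\big([\tilde w]_{x_i}^2+[\tilde w]_{x_i'}^2\big).\]
We integrate over $x_i'$ and sum over $i$. By \eqref{eq:sum}, the result is $\prec n^{-1}\nu_I\|w\|^2$. The same holds for the adjoint, with $\nu_{I'}$ in place of $\nu_I$. Clouds outside $\G$ contribute negligibly to every moment, since $\|Z\|\le n^C$. Lemma \ref{lem:ES}, applied to $\left(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\right)$, yields
\[\E\|Z\|^{2p}\le C_p\,n^C\big(n^{\kappa-1}(\nu_I+\nu_{I'})\big)^p\]
for every fixed $p$ and $\kappa>0$, with $C$ independent of $p$. Markov's inequality proves the claim for fixed parameters. We finish with a union bound over $r$, $I$, $I'$ and a polynomially fine grid of values of $\lambda$, using that $Z$ is $n^C$-Lipschitz in $\lambda$.
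\end{proof}

\subsection{The mean}

\begin{proposition}\label{prop:mean}
There is a function $\sigma:[0,\infty)\to\R$, depending only on $m,n,k,r,\lambda$ and the type of graph, such that, up to a negligible error,
\begin{equation}\label{eq:bias}
\|N^{-1/2}(\E S-\sigma(\Delta))N^{-1/2}\|\prec\beta .
\end{equation}
It has a unique zero $\Lambda$. Moreover $\Lambda\asymp\lambda$, and
\begin{equation}\label{eq:symbol}
\frac{\sigma(t)}{t-\Lambda}\asymp\frac1{1+r^2t}\qquad\text{for all }t\ne\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
In this proof, primes refer to the same construction for $n$ uniform points $X'$ on the flat torus $\R^m/\Z^m$.

\emph{Step 1: comparison with a flat cloud.} Fix $x\in\M$. Use normal coordinates to identify $B(x,4R)$ with a ball about the origin in the torus. In this ball, the two volume elements and the two distances agree up to factors $1+O(R^2)$. Take either $\psi=r^m\psi_y$ and $\psi'=r^m\psi_y'$ for some $y\in B(x,R)$, or $\psi=\psi'=1$. Put
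\[P=r^{-2}QH^{-1}\psi(x),\qquad P'=r^{-2}Q'H'^{-1}\psi'(x),\]
with the value zero off the respective good events. In the first case $P=r^mT(x,y)$, and in the second $T1(x)=1+\lambda r^2P$ on $\G$. We claim that, up to a negligible error,
\begin{equation}\label{eq:PP}
|\E P-\E P'|\prec\beta .
\end{equation}

Couple the samples independently over $i$, so that $x_i$ and $x_i'$ either coincide in $B(x,4R)$ or both lie outside it, except with probability $CR^{m+2}$. We may restrict to $\G\cap\G'$. Let $A_1$ count the points of $B(x,4R)$ that belong to only one cloud. Let $A_2$ count the edges in $B(x,3R)$ that belong to only one graph. With $\theta=R^2+\eps$, we have
\begin{equation}\label{eq:A}
\E A_1\le CnR^{m+2},\qquad\E[A_2\one_{\G\cap\G'}]\le CnkR^m\theta .
\end{equation}
To see the second bound, first change the points and then the distance. Changing the points alters at most $CkA_1$ entries of the relevant neighbor lists. By \eqref{eq:dist}, the Euclidean and the flat distances from a point $z$ are proportional on $B(z,2\eps)$, up to a factor $1+O(\theta)$. So changing the distance alters at most as many entries in the list of $z$ as there are points of $X'$ at flat distance in $(\varrho,(1+C\theta)\varrho]$ from $z$. Here $\varrho\le2\eps$ is the flat distance to the $k$-th neighbor. Given $z$ and $\varrho$, the farther points are uniform outside the ball of radius $\varrho$, so this number has mean at most $Ck\theta$. For $\eps$-graphs, count instead the pairs at distance $(1+O(\theta))\eps$.

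Let $u=r^{-2}H^{-1}\psi$ and $u'=r^{m-2}H'^{-1}\psi_x'$. By Lemma \ref{lem:decay}, both are bounded by $C$ and have oscillation $\prec\eps/r$ on balls of radius $4\eps$. We may also set $u'=0$ outside $B(x,2R)$ at negligible cost. Within the chart, extend each function to the other cloud by nearest points. Write $H(\cdot,\cdot)$ and $H'(\cdot,\cdot)$ for the bilinear forms. Then
\[r^2H(u',u)=\ip{u'}\psi_n,\qquad r^2H'(u',u)=r^mQ'u(x),\qquad r^mP'=\ip{u'}{\psi'}_n',\]
and therefore
\[r^m(P-P')=r^m(Q-Q')u(x)+r^2(H'-H)(u',u)+\ip{u'}\psi_n-\ip{u'}{\psi'}_n' .\]
For $|\varphi|\le C$, the definition of $J$ gives
\[|(J-J')\varphi(z)|\le CR^2+Ck^{-1}\#\big((X\triangle X')\cap B(z,2\eps)\big).\]
By (G3), it follows that $r^m|(Q-Q')\varphi|\le C(r^mR^2+A_1/n)$ on $B(x,3R)$. This controls all terms that involve $Q$ or $\psi_y$. The remaining sums over vertices differ by at most $CA_1/n$, and $r^2|(b'-b)(u',u)|\prec A_2/(nk)$. Hence
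\[r^m|P-P'|\prec R^{m+2}+\frac{A_1}n+\frac{A_2}{nk}.\]
By \eqref{eq:A}, $|\E P-\E P'|\prec r^2+\eps\le2\eps$. In the flat case the identification is an isometry and the coupling is exact, so only negligible errors remain. This proves \eqref{eq:PP}.

\emph{Step 2: the function $\sigma$.} Let $K_0(z)=\E T'(0,z)$. Lemma \ref{lem:decay}, applied to the $z$-derivatives of $\psi_z'$, gives $|\nabla^iK_0(z)|\le C_ir^{-m-i}e^{-a|z|/r}$. Step 1, applied to the torus itself with a rotated frame, shows that $K_0$ is radial on $\{|z|\le R\}$ up to a negligible error. Let $K$ be its average over rotations, multiplied by a smooth radial cutoff that passes from $1$ to $0$ between the radii $R/2$ and $R$. Write $\widehat K(\xi)=F(|\xi|^2)$ and define $\sigma=r^{-2}(1-F)$.

Let $\mathcal E=\E T-F(\Delta)$. By \eqref{eq:PP} and (G3), up to negligible errors,
\[|\mathcal E(x,y)|\prec\beta r^{-m}\one_{d(x,y)\le R},\qquad|\mathcal E1|\prec\beta\lambda r^2 .\]
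For the second bound we used that $F(0)=\int K$ differs negligibly from $\E T'1(0)$. Since $\mathcal E$ is symmetric,
\[\ip v{\mathcal Ev}=\int(\mathcal E1)v^2\,d\mu-\frac12\iint\mathcal E(x,y)(v(x)-v(y))^2\,d\mu\,d\mu .\]
The splitting $v=v'+v''$ used for \eqref{eq:sum} gives $r^{-m}\iint_{d\le R}(v(x)-v(y))^2\,d\mu\,d\mu\prec r^2\ip v{Nv}$. This proves \eqref{eq:bias}.

\emph{Step 3: the shape of $\sigma$.} We have $F(t)=\int K(z)\cos(\sqrt t\,z_1)\,dz$. The decay of $K$ gives
\[|\sigma|\le Cr^{-2},\qquad\Big|\frac{d\sigma}{dt}\Big|\le C,\qquad\Big|\frac{d^2\sigma}{dt^2}\Big|\le Cr^2,\]
and shows that $\sigma$ is $C/r$-Lipschitz as a function of $\sqrt t$. By \eqref{eq:coercive}, \eqref{eq:var} and $\|\nabla Qu\|^2\le Cb(u)$, on $\G$ we have
\[S\ge c\min(\Delta,r^{-2})-C\lambda,\qquad\ip1{S1}\le-\lambda .\]
We use these inequalities on the torus, where $\E S'-\sigma(\Delta)$ is negligible. They give $-\sigma(0)\asymp\lambda$. Every $\sqrt t$ is within $2\pi$ of a frequency of the torus, so they also give
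\[\sigma(t)\ge c\min(t,r^{-2})-o(r^{-2})\qquad\text{for all }t\ge0.\]
Take $t_0=c'r^{-2}$ with $c'$ small. The mean slope of $\sigma$ on $[0,t_0]$ is at least $c-o(1)$, and the slope varies there by at most $Cc'$. Hence $d\sigma/dt\asymp1$ on $[0,t_0]$, while $\sigma\asymp r^{-2}$ on $[t_0,\infty)$. As $\lambda=o(t_0)$, the remaining assertions follow.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Upper bounds}
Write $N^{-1/2}SN^{-1/2}=\Sigma+W$, where $\Sigma=N^{-1}\sigma(\Delta)$. By \eqref{eq:symbol}, $\Sigma f_j=\Sigma_jf_j$, where $\Sigma_j$ has the same sign and the same order of magnitude as $(\lambda_j-\Lambda)/(\lambda_j+\Lambda)$. Propositions \ref{prop:fluct} and \ref{prop:mean} give
\begin{equation}\label{eq:W}
\|\Pi_IW\Pi_{I'}\|\prec\beta+(\nu_I/n)^{1/2}+(\nu_{I'}/n)^{1/2}
\end{equation}
whenever $I$ and $I'$ are unions of at most two intervals.

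This holds for all admissible pairs at once. We may therefore take $\lambda=\lambda_l^n$, and let $r$ be the largest value that is admissible with this $\lambda$. Such a value exists for $2\le l\le l_*$, by Lemma \ref{lem:basic}(v). The zero of $\sigma$ for this choice of $r$ defines the function $\Lambda(\lambda)$. For Theorem \ref{thm:values} we treat the flat case like the general one, so that $\Lambda$ does not depend on $\M$.

\begin{proof}[Proof of Theorem \ref{thm:values}]
Write $\Gamma=\Gamma_l(\delta)$, fix $\kappa>0$, and suppose that
\begin{equation}\label{eq:small}
n^\kappa(\Gamma+\beta)\le\delta\le1 .
\end{equation}
We divide the indices into $O(\log n)$ blocks:
\begin{itemize}
\item the central block $I_0=\{j:|\lambda_j/\lambda_l-1|\le\delta\}$;
\item the near blocks $\{j:t/2<|\lambda_j/\lambda_l-1|\le t\}\setminus I_0$, for $t=1,\frac12,\frac14,\dots$ with $t\ge\delta$;
\item the far blocks $\{j:t<\lambda_j\le2t\}$, for $t=2\lambda_l,4\lambda_l,\dots$ with $2t\le r^{-2}$;
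\item one block containing all remaining indices.
\end{itemize}
Let $\omega$ be the diagonal operator with entries $\omega_j=\delta+|\lambda_j-\lambda_l|/(\lambda_j+\lambda_l)$. On each block $I$ these entries are comparable to a single number $\omega_I$.

Since $m\ge2$, we have $1/(n\eps^{m/2})\le C\eps$. So the choice of $r$ gives $1/(nr^m)\prec\beta+l/n\le\beta+\Gamma$. By \eqref{eq:nu}, we have $\nu_I/n\le C\omega_I\Gamma$ on the central and near blocks, and
\begin{equation}\label{eq:nuI}
\nu_I/n\prec\omega_I(\Gamma+\beta)\qquad\text{on all blocks.}
\end{equation}
Summing \eqref{eq:W} over pairs of blocks, and using $\omega_I\ge c\delta$, we obtain
\begin{equation}\label{eq:rel}
\|\omega^{-1/2}W\omega^{-1/2}\|\prec\Big(\frac{\Gamma+\beta}\delta\Big)^{1/2}.
\end{equation}
By \eqref{eq:small}, the left side is $o(1)$.

Recall that $\Lambda\asymp\lambda\asymp\lambda_l$. If $\Lambda>(1+\delta/2)\lambda_l$, then $\Sigma_j\le-c\omega_j$ for $j\le l$. By \eqref{eq:rel}, $S$ is then negative definite on $\Span\{f_1,\dots,f_l\}$. By Lemma \ref{lem:exact}, $\L$ has $l$ eigenvalues strictly below $\lambda_l^n$, which is impossible. If $\Lambda<(1-\delta/2)\lambda_l$, then $\Sigma_j\ge c\omega_j$ for $j\ge l$. Then $S$ is positive definite on a space of codimension $l-1$, so $\L$ has at most $l-1$ eigenvalues in $[0,\lambda_l^n]$. This is also impossible. Hence
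\begin{equation}\label{eq:center}
|\Lambda-\lambda_l|\le\delta\lambda_l/2 .
\end{equation}
By \eqref{eq:Gamma}, the value $\delta=n^{2\kappa}\big(\eps+l/n+(l^{1-1/m}/n)^{1/2}\big)$ satisfies \eqref{eq:small} unless it exceeds one. In that case $\Lambda\asymp\lambda_l$ suffices. Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vectors}]
If \eqref{eq:small} fails, the right side of the asserted estimate is at least $cn^{-\kappa}$, and the left side is at most one. Since $\kappa$ is arbitrary, we may assume \eqref{eq:small}. The derivation of \eqref{eq:nuI}--\eqref{eq:center} is valid for both values of $\beta$.

Let $u=u_l$ and $w=\lambda^{-1/2}N^{1/2}Qu$. Lemma \ref{lem:basic}(1) gives $\|w\|\le C$, and Lemma \ref{lem:exact} gives
\begin{equation}\label{eq:w}
\Sigma w=-Ww .
\end{equation}
Put $w^\perp=w-\Pi_{I_0}w$. By \eqref{eq:center}, $|\Sigma_j|\asymp\omega_j$ for $j\notin I_0$. Hence
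\[\|\omega^{1/2}w^\perp\|\le C\|\omega^{-1/2}W\omega^{-1/2}\|\,\big(\sqrt\delta+\|\omega^{1/2}w^\perp\|\big),\]
and \eqref{eq:rel} gives $\|\omega^{1/2}w^\perp\|\prec(\Gamma+\beta)^{1/2}$. We insert this back into \eqref{eq:w}. For a block $I\ne I_0$, \eqref{eq:W} and \eqref{eq:nuI} give
\begin{align*}
\omega_I\|\Pi_Iw\|&\prec\beta+(\nu_I/n)^{1/2}+(\nu_{I_0}/n)^{1/2}+(\Gamma+\beta)^{1/2}\|\omega^{1/2}w^\perp\|\\
&\prec(\nu_I/n)^{1/2}+(\delta\Gamma)^{1/2}+\beta,
\end{align*}
where we used $\Gamma\le\delta$.

We now estimate $\Pi_IJu$, using $q\ge\frac12$ on $[0,r^{-2}]$. On a near block,
\[\|\Pi_IJu\|\le C\|\Pi_Iw\|\prec(\Gamma/\delta)^{1/2}+\beta/\delta .\]
On a far block at level $t$ we have $\nu_I\le Ct^{m/2}$, by \eqref{eq:nu} and (G1). Therefore
\begin{equation}\label{eq:far}
\|\Pi_IJu\|\le C\Big(\frac\lambda t\Big)^{1/2}\|\Pi_Iw\|\prec\Big(\frac{\lambda\,t^{m/2-1}}n\Big)^{1/2}+(\delta\Gamma)^{1/2}+\beta .
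\end{equation}
Since $t\le\eps^{-2}$ and $m\ge2$, the first term on the right is at most $C\eps\sqrt\lambda$.

Next consider a dyadic shell $I=\{j:t<\lambda_j\le2t\}$ with $r^{-2}<2t\le(2\eps\log n)^{-2}$. Choose a power of two $\tilde r<r$ with $2t\le\tilde r^{-2}<8t$. The pair $(\tilde r,\lambda)$ is admissible, so \eqref{eq:W} and \eqref{eq:w} hold for it as well. For this pair $\Sigma_j\asymp1$ on $I$, and every $\nu_{I'}$ is at most $Ct^{m/2}$. Taking $I'$ to be the set of all indices, we obtain \eqref{eq:far} for this shell too. The remaining high frequencies contribute at most $C\eps\log n\,\|\nabla Ju\|\prec\eps\sqrt\lambda$.

Summing, we find that $f=\Pi_{I_0}Ju\in V_l(\delta)$ satisfies
\[\|Ju-f\|\prec(\Gamma/\delta)^{1/2}+\beta/\delta+\eps\sqrt\lambda.\]
Finally, Lemma \ref{lem:basic}(2) with $s=\lambda^{-1/2}$ gives $\|u-f\|_n\le2\|Ju-f\|+C\eps\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
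In this proof constants may depend on $l$. For the upper bound, take $\delta$ to be a constant smaller than the relative spectral gap at $\lambda_l$, and note that $n^{-1/2}\le C\eps$.

For the lower bound, let $t=\eps k^{-3}$. Replace $x_i$ by a uniform point $x_i'$ of $B(x_i,t)$. The law of the new cloud is at most twice the law of $X$. If both clouds are in $\G$, a neighbor list can change only if there are two other sample points $y,y'\in B(x_i,5\eps)$ such that $|x_i-y|$ is within $Ct$ of $|x_i-y'|$ or of $|y-y'|$. This has probability at most $Ck^2t/\eps=o(1)$. An $\eps$-graph changes with probability at most $Ckt/\eps$. So, with probability $1-o(1)$, both clouds are in $\G$ and have the same eigenvector $u_l$, whose $i$-th entry we call $u^i$.

Let $f,f'\in V_l$ be its best approximations on the two clouds. On $\G$ the Gram matrix of an orthonormal basis of $V_l$ is close to the identity, and $|u^i|\le\sqrt n$. Hence $\|f\|_{C^2}\le C$, and on the event just described $\|f-f'\|_\infty\le Ct/\sqrt n$. On that event,
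\[|f(x_i)-f(x_i')|^2\le3|u^i-f(x_i)|^2+3|u^i-f'(x_i')|^2+Ct^2/n .\]
Taking expectations and averaging over $i$ gives
\[ct^2\,\E\big[\|\nabla f\|_n^2\one_\G\big]\le9\,\E\dist(u_l,V_l)^2+o(t^2).\]
On $\G$ we have $\|\nabla f\|_n^2\ge c\|f\|_n^2=c(1-\dist(u_l,V_l)^2)$, and the result follows.
\end{proof}

\subsection{The lower bound}
Inserting a point adds both mass and Dirichlet energy, and the two effects compete. The next lemma finds many places at which the mass dominates.

\begin{lemma}\label{lem:peak}
Let $g:\M\to\R^p$ have orthonormal components, each as in (G2) at scale $s$. For every sufficiently small $\zeta>0$ there is a measurable $\theta:\M\to\R^p$ with $|\theta|\le1$ such that the functions $\varphi_y=\theta(y)\cdot g$ satisfy
\[\sup_{B(y,\zeta s)}|\nabla\varphi_y|\le C\zeta s^{-1}|\varphi_y(y)|\quad\text{for all }y,\qquad\int\varphi_y(y)^2\,d\mu(y)\ge c\zeta^{2m}p .\]
\end{lemma}

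\begin{proof}
Let $h(y,z)=(1+\zeta d(y,z)/s)^{m+1}$, so that $h(x,z)\le h(x,y)h(y,z)$. Call $y$ a \emph{peak} if $|g(z)|^2\le|g(y)|^2h(y,z)$ for all $z$. For any $x$, a maximizer $y$ of $|g|^2/h(x,\cdot)$ is a peak, and $|g(x)|^2\le|g(y)|^2/h(x,y)$. Let $\{y_i\}$ be a maximal $2\zeta s$-separated set of peaks. Then $|g(x)|^2\le C\sum_i|g(y_i)|^2/h(x,y_i)$, and integration gives
\begin{equation}\label{eq:peaks}
p\le C(s/\zeta)^m\sum_i|g(y_i)|^2 .
\end{equation}
Let $\theta_i=g(y_i)/|g(y_i)|$ and $\varphi=\theta_i\cdot g$. Then $\varphi^2\le|g(y_i)|^2h(y_i,\cdot)$, with equality at $y_i$. It follows that $|\nabla\varphi(y_i)|\le C\zeta s^{-1}|g(y_i)|$ and $\Phi_\varphi(y_i)\le C|g(y_i)|$. By (G2), on $B(y_i,2\zeta s)$ we have $|\nabla\varphi|\le C\zeta s^{-1}|g(y_i)|$ and $\varphi\ge|g(y_i)|/2$. Set $\theta=\theta_i$ on the disjoint balls $B(y_i,\zeta s)$, and $\theta=0$ elsewhere. The integral bound follows from \eqref{eq:peaks}.
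\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $\lambda=L^{2/m}$ and $s=\lambda^{-1/2}$, so that $\eps/s\le Cc_0^{1/m}$. By Lemma \ref{lem:basic}(v), on $\G$ the eigenvalues $\lambda_L^n,\dots,\lambda_{2L}^n$ lie in $[2c_1\lambda,C_1\lambda/2]$ for some constants $c_1,C_1$. All integrals in $t$ below are over $[c_1\lambda,C_1\lambda]$.

We first fix a small constant $\zeta$ for Lemma \ref{lem:peak}, then a small $\delta$, and finally $c_0\le\delta^8$ and $C_0$. The constants $c,C$ do not depend on the last three. We may assume that $4\eps\le\zeta s$, and that $\gamma\le\delta$ in Lemma \ref{lem:basic}. Define
\[p=\Big\lfloor\frac{\delta^5L^2}n\Big\rfloor,\qquad\eta=\frac{\lambda p}{\delta L}\le\delta^4\lambda .\]
For $C_0$ large we have $p\ge\delta^{-7}$ and $D\le\delta^2p$. Suppose that the conclusion of the theorem is false.

\emph{Step 1: an almost deterministic group of eigenvectors.} The range $[L,2L)$ contains at least $L/2p$ disjoint intervals of $p$ indices. By averaging, one of them, $I$, satisfies
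\[\E\sum_{l\in I}\dist\big(u_l,\Span\{g_j:|j-l|\le D\}\big)^2\le C\delta^2p,\qquad\E\Big[\one_\G\osc_{l\in I}\lambda_l^n\Big]\le\frac{C\lambda p}L=C\delta\eta .\]
Let $g=(g_j)_{j\in I}$. For vector-valued or complex functions, squared norms and energies are summed over real components. By (G2), $g$ has the envelope $\Phi=C(\sum_{j\in I}\Phi_{g_j}^2)^{1/2}$, and $\|\Phi\|^2+\|\Phi\|_n^2\le Cp$ on $\G$. By Lemma \ref{lem:basic}(2), on $\G$ the Gram matrix of $g$ in $L^2(\mu_n)$ is within $o(1)$ of the identity in operator norm. For all but $2D$ indices $l\in I$, the set $\{j:|j-l|\le D\}$ lies in $I$. Markov's inequality now shows that, with probability at least $\frac12$, the event $\G$ holds and
\begin{equation}\label{eq:group}
\sum_{l,j\in I}\ip{u_l}{g_j}_n^2\ge(1-C\delta^2)p,\qquad\osc_{l\in I}\lambda_l^n\le C\delta\eta .
\end{equation}

For $z=t+i\eta$ define
\[v=-i\eta(\L-z)^{-1}g,\qquad e=v-g,\qquad G_t=\int gv^{\mathsf T}d\mu_n,\qquad\vartheta_t=1-\frac1p\re\tr G_t .\]
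The $p\times p$ matrix $G_t$ is complex symmetric, and has norm at most $2$ on $\G$. The spectral theorem gives
\[\re\tr G_t=\sum_{j\in I}\sum_{l=1}^n\frac{\eta^2\ip{u_l}{g_j}_n^2}{(\lambda_l^n-t)^2+\eta^2}=\|g\|_n^2-\|e\|_n^2 .\]
Let $\chi$ equal $1$ on $(-\infty,\delta]$, vanish on $[2\delta,\infty)$, and be linear in between. Put
\[\chi_t=\chi(\vartheta_t)\one_\G,\qquad Y=\frac1\eta\int\chi_tG_t\,dt,\qquad\Omega=\frac1\eta\,\E\int\chi_t\,dt .\]
Since $\int\re\tr G_t\,dt\le\pi\eta\|g\|_n^2$, we have $\int\chi_t\,dt\le C\eta$. Under \eqref{eq:group}, $\vartheta_t\le C\delta^2\le\delta$ on an interval of length $\delta\eta$. Therefore
\begin{equation}\label{eq:Omega}
\|Y\|_2\le C\sqrt p,\qquad c\delta\le\Omega\le C .
\end{equation}

\emph{Step 2: local estimates.} In this step we work on $\G$. For a function $\varphi$ on $X$ and $y\in\M$, let
\[\loc\varphi(y)=\eps^{-1}\osc_{B(y,4\eps)}\varphi+\sqrt\lambda\max_{B(y,4\eps)}|\varphi| .\]
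Suppose that $|(\L-z)\varphi|\le\gamma_1\eps^{-1}\sqrt\lambda\,\Phi$. Then at each vertex, $\varphi$ equals its average over the neighbors plus $O(\eps^2\lambda|\varphi|+\gamma_1\eps\sqrt\lambda\,\Phi)$. Since $\eps^2\lambda$ is small and $\Phi$ varies by a bounded factor on balls of radius $s$, we obtain
\[\loc\varphi(y)^2\le C\avg_{B(y,6\eps)}\big(|\nabla_\eps\varphi|^2+\lambda|\varphi|^2\big)+C\gamma_1^2\lambda\Phi(y)^2.\]
Hence
\begin{equation}\label{eq:loc}
\int\loc\varphi^2\,d(\mu+\mu_n)\le C\big(b(\varphi)+\lambda\|\varphi\|_n^2+\gamma_1^2\lambda p\big).
\end{equation}
This applies to $v$ with $\gamma_1=\eta/\lambda$. The spectral theorem gives $\int(b(v)+\lambda\|v\|_n^2)\,dt\le\pi\eta(b(g)+\lambda\|g\|_n^2)$, and so
\begin{equation}\label{eq:locv}
\iint\loc v^2\,d(\mu+\mu_n)\,dt\le C\eta\lambda p .
\end{equation}

Since $(\L-z)e=-(\L-t)g$, Lemma \ref{lem:basic}(3) shows that \eqref{eq:loc} also applies to $e$, with $\gamma_1=C\delta$. Suppose that $\chi_t\ne0$. Then $\|e\|_n^2\le3\delta p$. We also have $\|\L v\|_n+\|\Delta g\|_n\le C\lambda\sqrt p$ and $b(e)\le4b(g)\le C\lambda p$. Write $b(e)=\ip{\L v}{\bar e}_n-b(g,\bar e)$, with pairings bilinear and summed over components, and apply Lemma \ref{lem:basic}(4) to the last term. This gives $b(e)\le C\sqrt\delta\,\lambda p$. Thus
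\begin{equation}\label{eq:loce}
\int\loc e^2\,d(\mu+\mu_n)\le C\sqrt\delta\,\lambda p\qquad\text{whenever }\chi_t\ne0 .
\end{equation}

\emph{Step 3: resampling one point.} Replace $x=x_1$ by an independent sample $x'$, and let primes refer to the new cloud $X'$. All quantities below are polynomially bounded, so we may ignore the event that one of the clouds is not in $\G$. Define the matrix
\[\partial(\varphi,\psi)=\frac1n\big(\varphi\psi^{\mathsf T}(x')-\varphi\psi^{\mathsf T}(x)\big),\]
and in this step regard $b$ as a matrix-valued bilinear form in the same way. Test the equation for $v$ with $v'$ and the equation for $v'$ with $v$, and subtract. For any extensions of $v$ and $v'$ to $X\cup X'$ we obtain
\begin{equation}\label{eq:id}
i\eta(G_t'-G_t)=(b'-b)(v,v')-z\,\partial(v,v')+i\eta\big(\partial(v,g)+\partial(g,v')\big).
\end{equation}
We will use exchangeability repeatedly. In the expectation of a quantity determined by the set $X$, evaluation at $x$ may be replaced by integration against $\mu_n$, and evaluation at $x'$ by integration against $\mu$. The roles are reversed for $X'$.

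First extend $v$ and $v'$ by nearest points. By \eqref{eq:move} and \eqref{eq:id}, the trace norm satisfies
\[n\eta\|G_t'-G_t\|_1\le C\sum_{y\in\{x,x'\}}\big(\loc v^2+\loc{v'}^2+\eta^2\lambda^{-1}\Phi^2\big)(y).\]
So \eqref{eq:locv} gives $\E\int\|G_t'-G_t\|_1\,dt\le C\lambda p/n$. Since $|\chi_t'-\chi_t|\le\|G_t'-G_t\|_1/(\delta p)$, we conclude that
\begin{equation}\label{eq:Omega1}
\Omega_1:=\frac1\eta\,\E\int|\chi_t'-\chi_t|\,dt\le\frac{C\lambda}{\delta n\eta},\qquad\text{and so}\qquad L\Omega_1\le\frac{CL^2}{np}\le C\delta^{-5}.
\end{equation}

Next extend $e$ and $e'$ by nearest points, and use $v=g+e$ and $v'=g+e'$ in \eqref{eq:id}. Let $\theta=\theta(x')$ and $\varphi=\varphi_{x'}$ be given by Lemma \ref{lem:peak}. Then
\[\re\big[in\eta\,\theta^{\mathsf T}(G_t'-G_t)\theta\big]=n(b'-b)(\varphi,\varphi)-t\varphi(x')^2+t\varphi(x)^2+\mathcal R_t,\]
where, by Young's inequality,
\[|\mathcal R_t|\le C\sum_{y\in\{x,x'\}}\Big(\delta^{1/4}\lambda\Phi^2+\delta^{-1/4}\big(\loc e^2+\loc{e'}^2\big)\Big)(y).\]
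The changed edges near $x'$ contribute at most $C\zeta^2\lambda\varphi(x')^2$ to $n(b'-b)(\varphi,\varphi)$. We fix $\zeta$ so that this is at most $\frac12c_1\lambda\varphi(x')^2$. The changed edges near $x$, and the term $t\varphi(x)^2$, contribute at most $C\lambda\Phi_\varphi(x)^2$. Hence
\begin{equation}\label{eq:response}
\re\big[in\eta\,\theta^{\mathsf T}(G_t'-G_t)\theta\big]\le-c\lambda\varphi(x')^2+C\lambda\Phi_\varphi(x)^2+|\mathcal R_t| .
\end{equation}

Let $\hat\chi_t=\min(\chi_t,\chi_t')$. In operator norm,
\[\chi_t'G_t'-\chi_tG_t=\hat\chi_t(G_t'-G_t)+O(|\chi_t'-\chi_t|).\]
We multiply \eqref{eq:response} by $\hat\chi_t/\eta$, integrate in $t$, and take expectations. The point $x'$ is independent of $\chi_t$, and $\varphi^2\le CL$ by (G1). So Lemma \ref{lem:peak} gives
\[\frac1\eta\,\E\int\hat\chi_t\,\varphi(x')^2\,dt\ge c\,\Omega p-CL\Omega_1 .\]
The second term in \eqref{eq:response} contributes at most $C\lambda\Omega$, by exchangeability given $x'$ and the bound $\|\Phi_\varphi\|_n\le C$. By \eqref{eq:loce}, the third contributes at most $C\delta^{1/4}\lambda\Omega p$. Altogether,
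\begin{equation}\label{eq:big}
n\eta\,\E\re\big[i\theta^{\mathsf T}(Y'-Y)\theta\big]\le-(c-C\delta^{1/4})\lambda\Omega p+C\lambda(\Omega+L\Omega_1)+Cn\eta\,\Omega_1\le-c\delta\lambda p .
\end{equation}
The last inequality uses \eqref{eq:Omega}, \eqref{eq:Omega1} and $p\ge\delta^{-7}$.

\emph{Step 4: the contradiction.} Let $\Theta(y)=\theta(y)\theta(y)^{\mathsf T}-\int\theta\theta^{\mathsf T}d\mu$. The matrix $Y$ is a symmetric function of the sample and is independent of $x'$. Therefore
\[\E\big[\theta(x')^{\mathsf T}(Y'-Y)\theta(x')\big]=\E\tr\big(Y\Theta(x_1)\big)=\frac1n\,\E\tr\Big(Y\sum_{j=1}^n\Theta(x_j)\Big).\]
The matrices $\Theta(x_j)$ are independent and centered, with $\E\|\Theta(x_j)\|_2^2\le1$. By \eqref{eq:Omega} and Cauchy--Schwarz, the right side has modulus at most $C\sqrt{p/n}$. Comparison with \eqref{eq:big} gives
\[c\delta\lambda p\le C\eta\sqrt{np}=C\lambda p\,\frac{\sqrt{np}}{\delta L}\le C\delta^{3/2}\lambda p,\]
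which is false for small $\delta$.
\end{proof}

\subsection{Sharp thresholds}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
If $\lambda_l$ has multiplicity at most $D$, then $V_l\subset\Span\{f_j:|j-l|\le D\}$. So Theorem \ref{thm:lower} gives (1). It also gives the first part of (4), because the multiplicity is $O(l^{1-1/m})$ by (G1). On the sphere, $V_l=V_l(\delta)$ for $\delta=cl^{-1/m}$. The second part of (4) then follows from Theorem \ref{thm:vectors} and \eqref{eq:Gamma}.

For (3), take $\delta=cn^\kappa l/n$, which lies in $[l^{-1/m},1]$. Then $\Gamma_l(\delta)\le Cl/n$ and $\beta/\delta\le\eps l^{1/m}$. By (G1), the indices that occur in $V_l(\delta)$ satisfy $|j-l|\le Cl\delta\le n^\kappa l^2/n$ if $c$ is small.

Part (2) follows from Theorem \ref{thm:vectors}, with $\beta=0$, and Lemma \ref{lem:torus} below.
\end{proof}

\appendix
\section{Spectral gaps of generic flat tori}

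Up to a common factor, the eigenvalues of a flat torus are the values $A(\xi)$, $\xi\in\Z^m$, of a positive definite quadratic form $A$. ``Almost every'' refers to Lebesgue measure on such forms, the torus being rescaled to volume one. The following first moment argument is in the spirit of Sarnak's work on pair correlation \cite{Sarnak}.

\begin{lemma}\label{lem:torus}
For almost every flat torus, all nonzero eigenvalues have multiplicity two. Moreover, for each $l$ in a set of density one there is $\delta\asymp(l\log^4l)^{-1}$ such that $V_l(\delta)=V_l$ and $\Gamma_l(\delta)\le Cn^{-1}l\log^4l$.
\end{lemma}

\begin{proof}
Let $A$ be uniformly distributed on a closed ball of positive definite forms. For $\xi'\ne\pm\xi$, the map $A\mapsto A(\xi)-A(\xi')$ is linear, with norm $\asymp|\xi-\xi'||\xi+\xi'|$. It is almost surely nonzero, which proves the first claim.

Let $L$ be a power of two and let $t\le1$. Consider the pairs $\xi'\ne\pm\xi$ with $|\xi|,|\xi'|\le CL^{1/m}$ and $|A(\xi)-A(\xi')|\le tA(\xi)$. Their expected number is at most
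\[CtL^{2/m}\Big(\sum_{0<|\xi|\le2CL^{1/m}}\frac1{|\xi|}\Big)^2\le CtL^2 .\]
Call $l\in[L,2L)$ \emph{bad} if, for some dyadic $t\in[L^{-2},1]$, more than $tL\log^4L$ indices $j$ satisfy $0<|\lambda_j-\lambda_l|\le t\lambda_l$. By Markov's inequality, the expected fraction of bad indices is $O(\log^{-3}L)$. This is summable over dyadic $L$, so almost surely the bad indices have density zero.

For an index $l$ that is not bad, choose a dyadic $\delta$ with $\frac14\le\delta L\log^4L\le\frac12$. Then $V_l(\delta)=V_l$. On a flat torus, the sum of $f_j(x)^2$ over an eigenspace equals the dimension of that eigenspace. Hence $n\Gamma_l(\delta)\le2/\delta+2L\log^4L$.
\end{proof}

\end{document}
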